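# The generalized degree formula over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized degree formula for morphisms to a smooth projective variety over any field. The coefficients are integral and the error terms are classes of smooth projective varieties. As a consequence, the derived algebraic cobordism ring of every field is the Lazard ring, as conjectured by Annala. The proof uses no resolution of singularities, alterations, or Hopkins–Morel isomorphism.

## 1. Introduction

Throughout, $k$ is any field, and a *variety* is a connected smooth projective $k$-scheme. Let $\mathbb L=\bigoplus_{d\ge0}\mathbb L_d$ be the Lazard ring, with its standard embedding in $\mathbb Z[\mathbf b]=\mathbb Z[b_1,b_2,\dots]$. We write $[Y]\in\mathbb Z[\mathbf b]$ for the generating polynomial of the Chern numbers of $-T_Y$. Let $n_X$ be the gcd of the degrees of the closed points of $X$, and let $s_j$ be the $j$-th power sum of Chern roots.

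### Known results

Let $q$ be a prime, $n=q^r-1>0$, and $t_n(X)=-\deg s_n(T_X)/q$. The main theorem of Borghesi [Bo] says that, in characteristic zero, a rational map $f:Y\dashrightarrow X$ of $n$-dimensional varieties satisfies
$$t_n(Y)\equiv\deg(f)\,t_n(X)\pmod{(q,n_X)}.\tag{1}$$
The strongest related results that I know are the following.

* **Formulas modulo $n_X$.** These are due to Rost and Merkurjev [Me] in characteristic different from $q$. In characteristic $q$ they are due to Haution [Ha1] for $q=2$ and to Primozic [Pr] in general. They allow singular schemes, but they treat only particular characteristic numbers. For the Euler characteristic see [Za, Ha2].
* **The generalized degree formula.** Levine and Morel [LM, §4.4] compare the whole cobordism classes of $Y$ and $X$, with error terms given by smooth varieties of smaller dimension over $X$. Their proof needs characteristic zero, since it uses resolution and weak factorization.
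* **The Hopkins–Morel isomorphism.** Hoyois [Ho] proved it away from the characteristic $p$, and Bachmann and Hopkins [BH] recently proved it at $p$. It gives a degree formula whose error terms are abstract classes in $\mathrm{MGL}^{2*,*}(X)$. The known ways to represent such classes by smooth varieties require resolution or the inversion of $p$.
* **Geometric cobordism.** Annala's derived cobordism $\Omega^*$ extends the Levine–Morel theory to all characteristics. He conjectured that $\Omega^*(\operatorname{Spec}R)=\mathbb L$ for Noetherian local rings $R$ [An2, Conjecture 1.1]. For fields of characteristic $p$ he proved this *in dimensions at most $2$, after inverting $p$*. He also proved generation by smooth varieties *over perfect fields, after inverting $p$*, extending [LS].

The recent preprint [Co] compares $\mathbb L$ with the diagonal part of algebraic cobordism. I have seen only part of it, which treats regular local rings under a resolution hypothesis.

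### New results

A *theory* is an oriented cohomology theory with push-forwards along quasi-smooth morphisms (§2). Examples are $\Omega^*$, Annala's finer precobordism $\underline\Omega^*$, and $\mathrm{MGL}^{2*,*}$.

**Theorem A.** *Let $k$ be any field, $A$ any theory, and $X$ a variety of dimension $n$. Let $f:Y\to X$ be a morphism, where $Y$ is projective of pure dimension $m$ and is smooth, or a local complete intersection (lci), or more generally a quasi-smooth derived scheme of virtual dimension $m$. Then*
$$[Y\to X]=\deg(f)\cdot1+\sum_i a_i\,[Z_i\to X]\qquad\text{in }A^{n-m}(X),$$
*where the $Z_i$ are smooth projective varieties with $\dim Z_i<n$, and $a_i\in\mathbb L_{m-\dim Z_i}$. Here $\deg(f)\in\mathbb L_{m-n}$ is the Chern number polynomial of the generic fibre. For $Y$ lci and $m=n$ it is the usual degree.*

**Theorem B.** *For every field $k$, the maps $\mathbb L\to\underline\Omega^*(k)\to\Omega^*(k)$ are isomorphisms. For every variety $X$, the $\mathbb L$-modules $\underline\Omega^*(X)$ and $\Omega^*(X)$ are generated by $1$ and the classes of varieties of smaller dimension over $X$.*

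Let $M(X)\subset\mathbb L$ be the ideal generated by the classes $[Z]$ of varieties with $\dim Z<\dim X$ that admit a morphism to $X$.

**Corollary C.** *In the situation of Theorem A, $[Y]\equiv\deg(f)[X]\pmod{M(X)}$.*

In §7 we deduce (1) and a higher degree formula over every field.

These results have the following limits. The target is projective, and I do not claim that $Z_i$ is birational to its image. In positive characteristic, a rational map is covered only when some lci scheme resolves its indeterminacy. Theorem B concerns derived cobordism; I make no claim about the original Levine–Morel presentation in characteristic $p$.

### Method

The strategy is Quillen's use of cyclic powers [Qu], which also underlies Rost's degree formula. In characteristic $p$, the quotient of $Y^p$ by $\mathbb Z/p$ is wildly singular. We replace $Y^p$ by the space of nonconstant maps to $Y$ from the Tate–Oort degeneration of $\mathbb Z/p$ to $\alpha_p$ [TO]. The group scheme acts freely on this space. For $p=2$ this is the geometry used by Rost [Ro] and Haution [Ha1]. Resolution of singularities is replaced by a variant of Hironaka's smoothing by linkage [Hi].

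## 2. Theories

Let $\mathbf{QS}$ be the category of projective quasi-smooth derived $k$-schemes. Its classical objects are the projective lci schemes. Every morphism from an object of $\mathbf{QS}$ to a smooth scheme is quasi-smooth. **All fibre products and zero loci are derived.** The bundle $\mathbb P(V)$ parametrizes lines in $V$.

A *theory* is a contravariant functor $A$ from $\mathbf{QS}$ to commutative graded $\mathbb L$-algebras, with $\mathbb L_d$ in degree $-d$, having the following structure.

* **(A1)** Finite disjoint unions go to products. Quasi-smooth morphisms $g:V\to W$ have functorial push-forwards $g_*$, which lower degree by the relative virtual dimension and satisfy base change and the projection formula. Put $[V\to W]=g_*1$.
* **(A2)** Vector bundles have natural nilpotent Chern classes satisfying the Whitney formula. The top Chern class is the class of the zero locus of any section. For line bundles, $c_1(L\otimes L')=F(c_1L,c_1L')$, where $F$ is the universal formal group law.
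* **(A3)** If $V$ has rank $r$ on $W$, then $A(\mathbb P(V))$ is free over $A(W)$ on $1,\xi,\dots,\xi^{r-1}$, where $\xi=c_1\mathcal O(1)$. In particular, the splitting principle holds.

Annala's $\underline\Omega^*$ and its quotient $\Omega^*$ are theories, and they are generated by the classes $[V\to W]$ [An1, An2]. Oriented motivic ring spectra also give theories [Kh].

We need one further example, denoted $C$. Adjoin the variables $b_i$ to motivic cohomology $H^{2*,*}$, and twist push-forwards by $c_{\mathbf b}(-T_g)$. Here $c_{\mathbf b}$ is the multiplicative class with $c_{\mathbf b}(L)=1+\sum b_ic_1(L)^i$ (cf. [LM, §4.1.9]). For smooth $X$ we have $C(X)=\mathrm{CH}(X)[\mathbf b]$. The class of $Y$ in $C(k)$ is $[Y]$, and $\mathbb L\to C(k)$ is the standard embedding.

**General choices.** If $k'/k$ is separable of degree $d$, then $\operatorname{Spec}k'$ is a divisor of degree $d$ on $\mathbb P^1$, so its class is $d$. Replacing $W$ by the $k$-scheme $W_{k'}$ therefore multiplies push-forwards from $W$ by $d$.

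If $k$ is finite, general choices can be made over every extension of sufficiently large degree. So, to prove that a push-forward lies in a given subgroup, we may make general choices as if $k$ were infinite, by using two coprime degrees. Modulo a prime $\ell$, one degree prime to $\ell$ suffices.

We use the following form of Quillen's projective bundle formula. Its proof will be reused in §5.

**Lemma 1.** *Let $V$ have rank $r\geq1$ on $W$, and let $\pi:\mathbb P(V)\to W$ be the projection. Then $\pi_*\xi^j$ is a universal homogeneous power series over $\mathbb L$ in the Chern classes of $V$. Modulo $\mathbb L_{>0}$, this series is the part of degree $j-r+1$ of $(1+c_1+\dots+c_r)^{-1}$.*

*Proof.* Let $x_i$ be the Chern roots. Put $\Lambda=\mathbb L[[c_1,\dots,c_r]]$ and $e(t)=\prod_iF(x_i,t)\in\Lambda[[t]]$. Write
$$e(\xi)-e(t)=(\xi-_Ft)\,\delta(\xi,t).$$
Let $\lambda=\mathcal O_{\mathbb P^N}(-1)$ and $t=c_1(\lambda^{-1})$, and consider $\pi':\mathbb P(V\oplus\lambda)\to W\times\mathbb P^N$. The section $\mathbb P(\lambda)$ has class $e(\xi)$. The divisor $\mathbb P(V)\times\mathbb P^N$ has class $\xi-_Ft$. Pushing forward gives
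$$1-e(t)\,\pi'_*1=\pi_*\delta(\xi,t).\tag{2}$$

We have $e(t)\equiv t^r$ modulo the $c_i$. By Weierstrass division, $1,\dots,t^{r-1}$ is a basis of $\Lambda[[t]]/(e)$ and of $A(W)[[t]]/(e)$. In the latter ring $t^{N+1}=0$ for large $N$. Moreover $e(\xi)=0$ on $\mathbb P(V)$.

Reduce $\delta$ modulo $e(\xi)$ and $e(t)$ to $\sum_{i,j<r}\delta_{ij}\xi^it^j$. Then (2) says that $\sum_i\delta_{ij}\pi_*\xi^i$ equals $1$ for $j=0$ and equals $0$ for $0<j<r$.

Modulo $\mathbb L_{>0}$ we have $\delta_{ij}=c_{r-1-i-j}$. Hence $\det(\delta_{ij})$, which is homogeneous of degree zero, has constant term $\pm1$ and is a unit of $\Lambda$. Solving the system proves the lemma for $j<r$. The relation $e(\xi)=0$ gives the remaining cases. ∎

Put $S_j(V)=\pi_*\xi^{r-1+j}$. For $1\le j\le r$, the lemma expresses $S_j$ as $-c_j$, plus a polynomial of weight $j$ in $c_1,\dots,c_{j-1}$, plus terms of higher weight in the $c_i$. Successive substitution terminates by nilpotence, and gives:

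**(S)** *The classes $c_j(V)$ for $j\geq1$, and the class $S_0(V)-1$, are polynomials over $\mathbb L$ without constant term in $S_1(V),\dots,S_r(V)$.*

## 3. Smoothing

**Proposition 2.** *Let $X$ be a variety and $g:W\to X$ a morphism in $\mathbf{QS}$. In any theory, $[W\to X]$ is an $\mathbb L$-linear combination of classes of varieties over $X$.*

*Proof.* Let $b(W)$ be the dimension of the closed subset where $W$ is not smooth over $k$, with $\dim\emptyset=-\infty$. Let $\Phi_b\subset A(X)$ be the $\mathbb L$-span of the classes $[W\to X]$ with $b(W)\le b$. It suffices to prove $\Phi_b\subset\Phi_{b-1}$ for $b\geq0$. Let $W$ be connected with $b(W)\le b$.

(a) *For line bundles $L_1,\dots,L_j$ on $W$, we have $g_*\prod c_1(L_i)\in\Phi_{b-j}$.*

The sheaf $\mathcal O_W$ has finitely many nonzero homotopy sheaves, all coherent. By Serre vanishing, every line bundle is therefore a ratio of two line bundles whose sections embed $W$ in projective space. By the formal group law we may assume that each $L_i$ is of this kind. A general hyperplane is transversal to the smooth locus, by Bertini's theorem, and contains no component of the nonsmooth locus. Cutting $j$ times proves (a).

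(b) *If $V$ has rank $r\geq1$, then $g_*(S_0(V)-1)\in\Phi_{b-1}$.*

By (S), it suffices to treat a monomial $S_{j_1}\cdots S_{j_a}$ with $a\ge1$ and all $j_i\ge1$. This is the push-forward of a product of $a(r-1)+\sum j_i$ first Chern classes on the $a$-fold fibre power of $\mathbb P(V)$. The nonsmooth locus of that fibre power has dimension at most $b+a(r-1)$. Apply (a).

(c) Embed $W$ over $X$ in $P=X\times\mathbb P^N$, with normal bundle $\mathcal N$ of rank $c\geq1$. Let $\widetilde P$ be the derived blow-up. It lies in $\mathbf{QS}$, its exceptional divisor is $E=\mathbb P(\mathcal N)$, and $\mathcal O(-E)|_E=\mathcal O(1)$. Away from the nonsmooth locus of $W$, it is the ordinary blow-up of a smooth centre. For these facts see [KR, Theorem 4.1.5] and [An2, §2.2].

It follows that $b(\widetilde P)\le b+c-1$. By (a),
$$g_*S_0(\mathcal N)=(\widetilde P\to X)_*\bigl(c_1\mathcal O(E)\cdot(c_1\mathcal O(-E))^{c-1}\bigr)\in\Phi_{b-1}.$$
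Together with (b), this gives $g_*1\in\Phi_{b-1}$. ∎

## 4. Reduction to the additive group law

Let $G(W)\subset A(W)$ be the $\mathbb L$-span of all classes $[V\to W]$. These subrings are stable under pull-back and push-forward. They contain first Chern classes of line bundles, and hence all Chern classes by (S).

They also satisfy (A3). Indeed, if $y=\sum y_i\xi^i$ lies in $G(\mathbb P(V))$, then every $\pi_*(y\xi^j)$ lies in $G(W)$. By Lemma 1, the matrix $(\pi_*\xi^{i+j})_{i,j<r}$ has determinant $\pm1$ plus a nilpotent. So every $y_i$ lies in $G(W)$.

Thus $G$ is a theory, and so is
$$H=G/\mathbb L_{>0}G.$$
In $H$, first Chern classes are additive, and for a bundle of rank $r$,
$$\pi_*\xi^j=0\quad(j<r-1),\qquad\pi_*\xi^{r-1}=1.\tag{3}$$
By Proposition 2, if $X$ is a variety of dimension $n$, the group $H^j(X)$ is generated by classes of varieties of dimension $n-j$. Our goal is the following statement.

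**Proposition 3.** *For every variety $X$, we have $H^j(X)=0$ for $j<0$, and $H^0(X)=\mathbb Z\cdot1$.*

We will show that the groups $H^j(X)$ for $j<0$, and $H^0(X)/\mathbb Z\cdot1$, are both divisible and of finite exponent.

## 5. A congruence at every prime

Fix a prime $\ell$, possibly equal to the characteristic. Put $\bar H=H/\ell$ and $w=(\ell-1)!$.

**Proposition 4.** *Let $f:Y\to X$ be a morphism of smooth projective schemes of pure dimensions $m\ge n$. In $\bar H(X)$, we have $f_*1=0$ if $m>n$, and $(f_*1)^\ell=f_*1$ if $m=n$.*

A separable extension of degree prime to $\ell$ is injective on $\bar H$, by transfer. So we may assume that either $\ell=\operatorname{char}k$, or $k$ contains a primitive $\ell$-th root of unity.

### 5.1. Integration on certain stacks

Let $\mathcal W$ be a derived algebraic stack. An *elementary cover of degree $d$* is the zero locus of a section of $\mathcal O(d)\otimes L$ on $\mathbb P(V)$, where $V$ and $L$ are bundles of ranks $2$ and $1$ on $\mathcal W$. A *cover* is a composite of elementary covers, and its degree is the product of their degrees. Covers are stable under base change. By (3), a cover $W'\to W$ of degree $d$ with $W\in\mathbf{QS}$ has $W'\in\mathbf{QS}$ and $[W'\to W]=d$.

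Call $\mathcal W$ *admissible* if it has a cover $W\to\mathcal W$ of degree $d$ prime to $\ell$ with $W\in\mathbf{QS}$. Suppose that $\mathcal W$ maps to a smooth projective scheme $X$, and let $\alpha$ be a polynomial in Chern classes of bundles on $\mathcal W$. Define
$$\int_{\mathcal W}\alpha=d^{-1}(W\to X)_*\alpha\in\bar H(X).$$
Passing to the fibre product of two covers shows that this is independent of the cover. The projection formula and the usual Chern class identities hold for these integrals. Pulling back to $W$ also gives two rules, for $\mathcal W$ admissible.

* **(I1)** If $\mathcal W'\to\mathcal W$ is a quasi-smooth closed immersion, then $\mathcal W'$ is admissible. If $\mathcal W'$ is the zero locus of a section of $V$, then $\int_{\mathcal W'}\alpha=\int_{\mathcal W}c_{\rm top}(V)\alpha$.
* **(I2)** If $\mathcal W'\to\mathcal W$ is a cover of degree $\ell$, then $\mathcal W'$ is admissible. If $\alpha$ and the map to $X$ come from $\mathcal W$, then $\int_{\mathcal W'}\alpha=0$.

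On a quotient $[U/\mathbb G_m]$, functions of degree $j$ on $U$ are sections of a line bundle $\mathcal O(j)$. We put $\xi=c_1\mathcal O(1)$.

**Lemma 5.** *Let $\mathbb G_m$ act on a smooth $k$-scheme $U$ of finite type, with all stabilizers contained in $\mu_w$. Suppose there is an affine invariant morphism $\varpi:U\to U_0$ with $U_0$ projective and $(\varpi_*\mathcal O_U)_0=\mathcal O_{U_0}$. Then $[U/\mathbb G_m]$ is admissible.*

*Proof.* Locally on $U_0$, write $U=\operatorname{Spec}D$ with $D=\bigoplus_{j\in\mathbb Z}D_j$. The degrees of the homogeneous functions not vanishing at a given point form a monoid. It contains integers of both signs, since otherwise the orbit closure would contain a fixed point. So it is a group, and it contains $w$ by the stabilizer hypothesis. Hence $D$ has a unit of degree $w$ locally on $U_0$, and $\mathcal O(w)$ descends to $U_0$.

Let $L$ be the twist of $\mathcal O(1)$ by a sufficiently ample line bundle on $U_0$. Then $L^w$ has sections $x_0,\dots,x_r$ without common zero. Adjoining sections $z_i$ of $L$ with $z_i^w=x_i$ gives a finite flat lci cover of degree $w^{r+1}$.

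Locally this cover is $[\operatorname{Spec}D'/\mathbb G_m]$, where $D'=D[z_0,\dots,z_r]/(z_i^w-x_i)$ has a unit of degree one. It is therefore the scheme $\operatorname{Spec}D'_0$. Each $D_j$ is a finite $D_0$-module, so $D'_0$ is finite over $D_0$. The cover is thus an lci scheme finite over $U_0$, hence projective. ∎

We use the following standard source of such quotients. Let $\mathcal R$ be a finitely generated $\mathbb Z$-graded algebra on a projective scheme $P$, with $\mathcal R_0=\mathcal O_P$. Then $U=\operatorname{Spec}\mathcal R\setminus V(\mathcal R_{>0})$ has the quotient $U_0=\operatorname{Proj}\mathcal R_{\ge0}$.

### 5.2. Degenerating the cyclic power

Put $\Theta=\mathbb F_\ell$ if $\ell=\operatorname{char}k$, and $\Theta=\mu_\ell(k)$ otherwise. Define
$$\Gamma=\Bigl\{(a,s)\in\mathbb A^2:\prod_{\theta\in\Theta}(a-\theta s)=0\Bigr\}\longrightarrow\mathbb A^1_s.$$
The equation is $a^\ell=s^{\ell-1}a$ in the first case and $a^\ell=s^\ell$ in the second.

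Let $R(Y)$ be the Weil restriction parametrizing pairs $(s,\ y:\Gamma_s\to Y)$. It is a scheme, smooth over $\mathbb A^1$ [BLR, §7.6]. Its fibre at $s=0$ is the jet scheme $J(Y)$ of maps $\operatorname{Spec}k[a]/(a^\ell)\to Y$. Evaluation at the points $a=\theta s$ gives a morphism $R(Y)\to Y^\ell$, and identifies the locus $s\neq0$ with $Y^\ell\times\mathbb G_m$.

The open sets $V^\ell$, with $V\subset Y$ affine, cover $Y^\ell$. The preimage of $V^\ell$ is the affine scheme $R(V)$. In affine coordinates on $V$, write
$$y(a)=y_0+y_1a+\dots+y_{\ell-1}a^{\ell-1}.$$
Scaling $(a,s)$ gives a $\mathbb G_m$-action on $R(Y)$. We normalize it so that $s$ has degree $-1$ and the coordinates of $y_i$ have degree $i$. Thus $R(Y)=\operatorname{Spec}\mathcal R$ for a graded algebra $\mathcal R$ on $Y^\ell$.

By Vandermonde interpolation, the coordinates of $s^iy_i$ are functions on $V^\ell$. Consequently
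$$\mathcal R_{-j}=s^j\mathcal O_{Y^\ell}\qquad(j\ge0).\tag{4}$$
The subscheme $V(\mathcal R_{>0})$ is the scheme $Y\times\mathbb A^1$ of constant maps. Let $R^\circ$ be its complement. At each point of $R^\circ$ some $y_i$ with $1\le i<\ell$ is nonzero, so the stabilizer lies in $\mu_w$. By Lemma 5,
$$\mathcal B=[R^\circ/\mathbb G_m]$$
is admissible.

Now put
$$R(f)=R(Y)\times_{R(X)}(X\times\mathbb A^1).$$
The map $R(f)\to R(Y)$ is a quasi-smooth closed immersion, because $X\times\mathbb A^1\to R(X)$ is a closed immersion of smooth schemes. There is an invariant map $R(f)\to X$. For a stack $\mathcal Z$ over $[R(Y)/\mathbb G_m]$, write $\mathcal Z_f$ for its base change to $[R(f)/\mathbb G_m]$.

**Lemma 6.** *For all $j\ge0$, we have $\int_{\mathcal B_f}\xi^j=0$ in $\bar H(X)$.*

*Proof.* We construct a smooth $\mathbb G_m$-scheme $Q$ and an equivariant map $R^\circ\to Q$ with the following properties.

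1. The map $\mathcal B\to[Q/\mathbb G_m]$ is an elementary cover of degree $\ell$.
2. The stack $\mathcal B_f$, with its map to $X$, is pulled back from a quasi-smooth closed substack of $[Q/\mathbb G_m]$.
3. All stabilizers on $Q$ lie in $\mu_w$.
4. We have $Q=R^\circ/\Theta$ for an action of $\Theta$ commuting with $\mathbb G_m$.

By properties 3 and 4, Lemma 5 applies to $Q$, with projective quotient $(\operatorname{Proj}\mathcal R_{\ge0})/\Theta$. Since $\mathcal O(1)$ comes from $[Q/\mathbb G_m]$, properties 1 and 2 and rules (I1) and (I2) then prove the lemma.

*Case $\ell\ne\operatorname{char}k$.* The family $\Gamma$ is the pull-back of $\{a^\ell=u\}\to\mathbb A^1_u$ along $u=s^\ell$. Let $R'(Y)$ be the Weil restriction along the latter family, and let $Q$ be its open subscheme of nonconstant maps.

Then $R^\circ\to Q$ is obtained by adjoining an $\ell$-th root of $u$, which gives properties 1 and 4. Property 2 holds with $Q\times_{R'(X)}(X\times\mathbb A^1_u)$. Property 3 holds because the coordinates of the $y_i$ are defined locally on $Q$.

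*Case $\ell=p=\operatorname{char}k$.* Now $\Gamma$ is a finite flat subgroup scheme of $\mathbb G_a\times\mathbb A^1$, with geometric fibres $\mathbb Z/p$ for $s\ne0$ and $\alpha_p$ for $s=0$. It acts on $R(Y)$ by
$$(\gamma y)(a)=y(a+\gamma).$$
The action is functorial in $Y$, trivial on constant maps, and compatible with scaling.

The action is free on $R^\circ$. Indeed, the stabilizer of a geometric point is a subgroup scheme of a group scheme of prime order. If it is nontrivial, it is the whole group. Then $y(a+\gamma)=y(a)$ for the universal $\gamma$, and setting $a=0$ shows that $y$ is constant.

The group $\Theta$ acts through the sections $\gamma=\theta s$, and this action commutes with $\mathbb G_m$. Preimages of $\Theta$-stable affine open subsets of $\operatorname{Proj}\mathcal R_{\ge0}$ form a $\Gamma$-stable affine cover of $R^\circ$. So the quotient $Q=R^\circ/\Gamma$ exists, and $R^\circ\to Q$ is a $\Gamma$-torsor. By faithful flatness, $Q$ is smooth. Invariance of a function under $\Gamma$ can be tested on $s\ne0$, which gives property 4.

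Property 2 holds with
$$Q\times_{[R(X)/\Gamma]}[(X\times\mathbb A^1)/\Gamma].$$
This maps to $X$ because $\Gamma$ acts trivially on $X\times\mathbb A^1$.

For property 1, let $\Gamma$ act on $\mathbb A^2$ by $(a,b)\mapsto(a+\gamma b,b)$. This preserves the binary form
$$a^p-s^{p-1}ab^{p-1},$$
whose zero scheme in $\mathbb P^1\times\mathbb A^1$ is $\Gamma$ itself. Twisting by the torsor $R^\circ\to Q$ exhibits $R^\circ$ as an elementary cover of $Q$ of degree $p$. The construction is $\mathbb G_m$-equivariant because the form is homogeneous in $(a,s)$.

For property 3, note that $s$ descends to $Q$, so stabilizers are trivial where $s\ne0$. Suppose that a scheme-valued point $\lambda$ of $\mathbb G_m$ fixes the image of a nonconstant geometric jet $y$. Then $y(\lambda a)=y(a+\gamma)$ for a point $\gamma$ of $\alpha_p$. Some coordinate of $y$ is a polynomial of degree $i$ with $1\le i<p$. Translation preserves its leading coefficient, so $\lambda^i=1$. ∎

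### 5.3. The contribution of the jets

Let $z$ be a coordinate of degree $1$, and put
$$\mathcal E=\bigl[\bigl((J(Y)\times\mathbb A^1_z)\setminus(Y\times0)\bigr)/\mathbb G_m\bigr].$$
This stack is admissible by Lemma 5, and it maps to $Y$.

**Lemma 7.** *In $\bar H(X)$, we have $\int_{\mathcal E_f}\xi^{(\ell-1)(m-n)}=w^{n-m}f_*1$.*

*Proof.* For a bundle $V$ with Chern roots $x_j$, put
$$\epsilon_V(t)=\prod_{i=1}^{\ell-1}\prod_j(x_j+it).$$
This polynomial has degree $(\ell-1)\operatorname{rk}V$ and leading coefficient $w^{\operatorname{rk}V}$. Its other coefficients are nilpotent.

On the scheme of jets that are constant modulo $a^i$, the coefficient of $a^i$ is a section of $T_Y\otimes\mathcal O(i)$. It cuts out transversally the jets that are constant modulo $a^{i+1}$. By (I1), requiring a jet in $Y$ to be constant therefore multiplies an integrand by $\epsilon_{T_Y}(\xi)$. In the same way, passing from $\mathcal E$ to $\mathcal E_f$ multiplies it by $\epsilon_{f^*T_X}(\xi)$.

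Put $\mu=(\ell-1)m$. It now suffices to prove, in $\bar H(Y)$, that
$$\int_{\mathcal E}\xi^j=0\quad(j<\mu),\qquad\int_{\mathcal E}\xi^\mu=w^{-m}.\tag{5}$$

We repeat the proof of (2). Put $e(t)=t\,\epsilon_{T_Y}(t)$ and $\delta(\xi,t)=(e(\xi)-e(t))/(\xi-t)$. Let $\lambda$ be the total space of $\mathcal O_{\mathbb P^N}(-1)$, with fibre coordinate of degree $1$, and let $t=c_1\mathcal O_{\mathbb P^N}(1)$. Form $\mathcal E'$ from $J(Y)\times\mathbb A^1\times\lambda$ by removing the zero section $Y\times\mathbb P^N$ and dividing by $\mathbb G_m$. It is admissible by Lemma 5.

Requiring the jet to be constant and $z$ to vanish gives $Y\times\mathbb P^N$, and multiplies the integrand by $e(\xi)$. Requiring the last coordinate to vanish gives $\mathcal E\times\mathbb P^N$, and multiplies it by $\xi-t$. Hence
$$1-e(t)\int_{\mathcal E'}1=\int_{\mathcal E}\delta(\xi,t)\qquad\text{in }\bar H(Y)[t]/(t^{N+1}).$$

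For large $N$, the polynomial $e(t)$ divides $t^{N+1}$. The right side has degree at most $\mu<\deg e$ in $t$, so it equals $1$ as a polynomial. The coefficient of $t^{\mu-j}$ in $\delta$ is a polynomial in $\xi$ of degree $j$, with coefficients from $Y$ and leading coefficient $w^m$. Induction on $j$ gives (5). ∎

### 5.4. Proof of Proposition 4

Let $\tau$ be a section of $\mathcal O_{\mathbb P^1}(1)$ vanishing exactly at $0$. In the product of $R(Y)$ with the total space of $\mathcal O_{\mathbb P^1}(1)$, impose the equation
$$sz=\tau,$$
where the fibre coordinate $z$ has degree $1$. Remove the locus where $y$ is constant and $z=0$. Call the result $U$, and put $\mathcal M=[U/\mathbb G_m]$.

Over $\mathbb P^1\setminus\infty$, the scheme $U$ is open in $R(Y)\times\mathbb A^1_z$. Over $\mathbb P^1\setminus0$, we have $\mathcal M=Y^\ell\times(\mathbb P^1\setminus0)$. So $U$ is smooth. Its stabilizers lie in $\mu_w$.

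Locally over $Y^\ell\times\mathbb P^1$, the graded algebra is $\mathcal R[z]/(sz-\tau)$. By (4), its degree zero part is the structure sheaf. The removed locus is the zero set of its positive part. So $\mathcal M$ is admissible by Lemma 5, and $\mathcal M_f$ is admissible by (I1).

There are three divisors on $\mathcal M$:

* $\{z=0\}=\mathcal B$, with line bundle $\mathcal O(1)\otimes\mathcal O_{\mathbb P^1}(1)$;
* $\{s=0\}=\mathcal E$, with line bundle $\mathcal O(-1)$;
* the fibre $Y^\ell$ over $\infty$, with line bundle $\mathcal O_{\mathbb P^1}(1)$.

Put $j=(\ell-1)(m-n)$. Additivity of $c_1$, rule (I1) on $\mathcal M_f$, and Lemmas 6 and 7 give
$$\int_{Y^\ell\times_{X^\ell}X}\xi^j=\int_{\mathcal B_f}\xi^j+\int_{\mathcal E_f}\xi^j=w^{n-m}f_*1.$$
Over $\infty$, the function $s$ trivializes $\mathcal O(-1)$, so $\xi=0$ there. The left side is therefore zero if $m>n$. If $m=n$, it is the class of the $\ell$-fold fibre power of $Y$ over $X$, which is $(f_*1)^\ell$. ∎

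## 6. Proof of Proposition 3

The power sums $s_j$, with $s_0$ the rank, are additive. They therefore define maps $K_0(P)\to H^j(P)$ for smooth projective $P$. Part (a) of the next lemma is a case of Riemann–Roch without denominators, with its usual proof.

**Lemma 8.** *Let $Y\subset P$ be a closed immersion of smooth projective schemes, of codimension $c\ge1$. Let $\sigma:\widetilde P\to P$ be the blow-up, $E$ its exceptional divisor, and $\zeta=c_1\mathcal O(-E)$.*

*(a) In $H(P)$, we have $s_c([\mathcal O_Y])=c!\,[Y\to P]$.*

*(b) Let $P'\to P$ be a morphism in $\mathbf{QS}$, let $\sigma'$ be the base change of $\sigma$, and let $u_1,\dots,u_c\in H^1(P')$. Then*
$$\sigma'_*\prod_i(u_i+\zeta)=\prod_iu_i-[Y\times_PP'\to P'].$$

*Proof.* Let $\mathcal N$ be the normal bundle. On the blow-up of $P\times\mathbb P^1$ along $Y\times0$, we have the equality of divisor classes
$$[P\times\infty]=[\widetilde P]+[\mathbb P(\mathcal N\oplus\mathcal O)].\tag{6}$$
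Let $\kappa$ be the $K_0$-class of the strict transform of $Y\times\mathbb P^1$. Its restrictions to the three divisors are $[\mathcal O_Y]$, zero, and the Koszul class of the section of $\mathcal N(1)$ cutting out $Y$. The identity
$$\sum_{I\subset\{1,\dots,c\}}(-1)^{|I|}\Bigl(-\sum_{i\in I}x_i\Bigr)^c=c!\,x_1\cdots x_c$$
shows that $s_c$ of this Koszul class is $c!\,c_c(\mathcal N(1))$. Multiplying (6) by $s_c(\kappa)$ and pushing to $P$ gives (a).

Pushing (6) itself to $P$ gives $\sigma_*1=1$, by (3). Since $\zeta^j=-[E]\zeta^{j-1}$, formula (3) also gives $\sigma_*\zeta^j=0$ for $0<j<c$, and $\sigma_*\zeta^c=-[Y\to P]$. Base change gives (b). ∎

**Lemma 9.** *Let $f:Y\to X$ be a morphism of varieties of dimensions $m\ge n$, and put $N=4m+3$. In $H(X)$, the class $N!\,f_*1$ is zero if $m>n$, and lies in $\mathbb Z\cdot1$ if $m=n$.*

*Proof.* A general projection embeds $Y$ in $\mathbb P^{2m+1}$. If $k$ is finite, we instead embed $Y_{k'}$ over $k$ in $\mathbb P^{2m+1}\times\mathbb P^1\subset\mathbb P^N$, and use two coprime degrees. So we may assume $Y\subset X\times\mathbb P^N$, of codimension $c=N-(m-n)$.

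The group $K_0(X\times\mathbb P^N)$ is generated by the classes $V\otimes\mathcal O(j)$, with $V$ a bundle on $X$. With $h=c_1\mathcal O(1)$,
$$s_c(V\otimes\mathcal O(j))=\sum_i\binom ci s_i(V)(jh)^{c-i}.$$
By (3), its push-forward to $X$ is zero if $c<N$, and is an integer if $c=N$. Now apply Lemma 8(a). ∎

For $j<0$, Proposition 4 shows that $H^j(X)$ is divisible by every prime, and Lemma 9 shows that it has finite exponent. Therefore
$$H^j(X)=0\qquad(j<0).\tag{7}$$
In particular $H^{<0}(k)=0$. Degree zero needs one more lemma.

**Lemma 10.** *Let $f:Y\to X$ be a morphism of $n$-dimensional varieties, of degree $d$. Then $f_*1-d$ is nilpotent in $\bar H(X)$, for every $\ell$.*

*Proof. Step 1: a class $y=[W\to X]\in\bar H^0(X)$ is nilpotent if the image $\Sigma$ of $W$ is not all of $X$.*

We use a version of Chow's moving argument. We may assume $n\ge1$. Let $\sigma:B\to X\times X$ be the blow-up of the diagonal. Choose a very ample line bundle $L$ on $X$ such that $(L\boxtimes L)(-E)$ is very ample on $B$. Put $h=c_1(L)$, and let $h_1,h_2$ be its pull-backs to $X\times X$.

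Fix a closed point $x\in X$. The scheme $\sigma^{-1}(X\times x)$ is the blow-up of $X_{k(x)}$ at a point, so $\sigma^{-1}(\Sigma\times x)$ has dimension less than $n$. The zero locus $D$ of $n$ general sections of $(L\boxtimes L)(-E)$ therefore misses this set.

Form $W_x=W\times_XD$ using the first projection, and map it to $X$ by the second. Its image misses $x$. By Lemma 8(b),
$$[W_x\to X]=\mathrm{pr}_{2*}\bigl((h_1+h_2)^n\,\mathrm{pr}_1^*y\bigr)-y.$$
The first term on the right vanishes. For $i<n$, the push-forward of $h^iy$ to the point lies in $\bar H^{i-n}(k)=0$. For $i=n$, we have $h^ny=0$, because the intersection of $n$ general hyperplanes misses $\Sigma$.

Thus $y=-[W_x\to X]$, up to a unit of $\mathbb F_\ell$ when $k$ is finite. The images of the $W_x$ are closed and have empty intersection, so finitely many of them have empty intersection. The corresponding fibre product is empty. Hence a power of $y$ is zero.

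*Step 2: if $f$ is dominant, then $d-f_*1$ is a class as in Step 1.*

Put $K=k(X)$. Embed $Y$ in $P=X\times\mathbb P^N$, with $N\ge1$, so that its generic fibre is a closed point $\eta$ of $\mathbb A^N_K=\{t_0\ne0\}$. The ideal of $\eta$ has generators $\phi_1,\dots,\phi_N$, where $\phi_i$ involves only the first $i$ coordinates, is monic of degree $d_i$ in the $i$-th, and $\prod d_i=d$.

Homogenize $\phi_i$ to a section of a line bundle
$$L_i=\mathcal O(*,\dots,*,d_i,0,\dots,0)$$
on $(\mathbb P^1_K)^N$. By monicity, the common zero scheme of these sections is still $\eta$.

Let $\Pi\subset\mathbb P^N\times(\mathbb P^1)^N$ be the zero locus of the $N$ equations $t_iu_i=t_0v_i$, where $[u_i:v_i]$ are coordinates on the $i$-th line. Both projections from $\Pi$ are isomorphisms over $\mathbb A^N$. By (3), $[\Pi\to\mathbb P^N]=1$. The class $\prod c_1(L_i)$ is $d$ times the class of the origin of $(\mathbb P^1)^N$. So its pull-back to $\Pi$ pushes forward to $d\in H(k)$.

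Put $P'=X\times\Pi$ and $\widetilde P'=\mathrm{Bl}_Y(P)\times_PP'$. The generic fibre of $\widetilde P'\to X$ is the blow-up of $\Pi_K$ at $\eta$. On it, the $\phi_i$ give sections of $L_i(-E)$ without common zero. After clearing denominators, they extend to sections of $L_i\otimes L'(-E)$ on $\widetilde P'$, for some line bundle $L'$ on $X$.

The common zero locus $W$ of these sections does not dominate $X$. By Lemma 8(b),
$$[W\to X]=(P'\to X)_*\prod_i\bigl(c_1L_i+c_1L'\bigr)-[Y\times_{\mathbb P^N}\Pi\to X]=d-f_*1.$$
Here the terms involving $c_1L'$ vanish because $H^{<0}(k)=0$. ∎

In the situation of Lemma 10, Proposition 4 gives $(f_*1-d)^\ell=f_*1-d$ in $\bar H(X)$. Nilpotence then forces $f_*1=d$ in $\bar H(X)$. So $H^0(X)/\mathbb Z\cdot1$ is divisible. It has finite exponent by Lemma 9, so it is zero. Together with (7), this proves Proposition 3. ∎

## 7. The main theorems and their consequences

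**Proof of Theorem A.** By Proposition 2, every element of $G^{>0}(X)$ is an $\mathbb L$-linear combination of classes of varieties of dimension less than $n$. By Proposition 3, every element of $G^j(X)$ with $j\le0$ is, up to an integer multiple of $1$, an $\mathbb L$-linear combination of elements of larger degree. Descending induction on $j$ gives
$$[Y\to X]=a_0\cdot1+\sum_ia_i[Z_i\to X],\qquad\dim Z_i<n,$$
with homogeneous coefficients in $\mathbb L$.

To identify $a_0$, apply this to the product theory $A\times C$. In $C(X)=\mathrm{CH}(X)[\mathbf b]$, take the component in $\mathrm{CH}^0(X)[\mathbf b]=\mathbb Z[\mathbf b]$. It vanishes on each $[Z_i\to X]$. On $[Y\to X]$ it is the Chern number polynomial of the generic fibre. Hence $a_0=\deg(f)$. ∎

**Proof of Theorem B.** Both theories are generated by the classes $[Y\to X]$, so Theorem A gives the statement about generators. For $X=\operatorname{Spec}k$ there are no $Z_i$, so $\mathbb L\to\underline\Omega^*(k)$ is surjective. The map $\underline\Omega^*(k)\to\Omega^*(k)$ is surjective by definition. The composite is injective by [An2, §2.3.2]. ∎

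**Proof of Corollary C.** Theorem A over $\operatorname{Spec}k$ shows that all the classes involved lie in $\mathbb L$. Now take $A=C$ in Theorem A and push forward to the point. ∎

For $m=n$, the modulus in Corollary C cannot be reduced. The group $\mathbb L$ is spanned by classes of products $V$ of projective spaces and Milnor hypersurfaces. So $M(X)\cap\mathbb L_n$ is spanned by classes $[V\times Z]$, where $V\times Z$ maps to $X$ with degree zero.

**Formula (1).** Let $m=n=q^r-1>0$. The number $t_n$ is integer valued on $\mathbb L_n$, and it vanishes on products of two classes of positive dimension. Applying it to $[Y]-\deg(f)[X]=\sum a_i[Z_i]$ leaves only the terms with $\dim Z_i=0$. Their degrees are divisible by $n_X$, so
$$t_n(Y)\equiv\deg(f)\,t_n(X)\pmod{n_X}.$$

Now let $f:Y\dashrightarrow X$ be a rational map of varieties. Suppose that it lifts to a morphism $Y'\to X$, where $Y'$ is an integral projective lci scheme with a birational morphism to $Y$. We have $n_X\mid n_Y$ by the Lang–Nishimura lemma. Applying the congruence to $Y'\to Y$ and to $Y'\to X$ proves it for $f$. In characteristic zero such a $Y'$ always exists, so this recovers (1).

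Finally, the argument that Levine and Morel use for their higher degree formula [LM, §4.4] now works over every field and at every prime.

**Corollary D.** *Let $q$ be a prime and $\psi:\mathbb L\to\mathbb F_q[v]$ a graded ring homomorphism, where $v$ has dimension $d>0$. Let*
$$X_r\to X_{r-1}\to\dots\to X_0=\operatorname{Spec}k$$
*be dominant morphisms of varieties with $\dim X_i=id$. Suppose that all closed points of each generic fibre have degree divisible by $q$. Then every morphism $f:Y\to X_r$ from a variety of dimension $rd$ satisfies $\psi[Y]=\deg(f)\,\psi[X_r]$. In particular, if $\psi[Y]\neq0$, then $f$ is dominant of degree prime to $q$.*

*Proof.* By Corollary C it suffices to prove $\psi(M(X_i))=0$. We use induction on $i$, starting from $M(X_0)=0$. Let $Z\to X_i$ be a morphism from a variety with $\dim Z<id$.

If $\dim Z<(i-1)d$, then $\psi[Z]=0$ by induction. If $\dim Z>(i-1)d$, then $\psi[Z]=0$ by the grading. If $\dim Z=(i-1)d$, then Corollary C and induction give
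$$\psi[Z]=\deg(Z/X_{i-1})\,\psi[X_{i-1}].$$
This degree is either zero or a multiple of the degree of a closed point of the generic fibre of $X_i\to X_{i-1}$. In both cases it is divisible by $q$. ∎

## References

* [An1] T. Annala, *Chern classes in precobordism theories*, arXiv:1911.12493.
* [An2] T. Annala, *Algebraic Spivak's theorem and applications*, arXiv:2101.04162.
* [BH] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.
* [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
* [Bo] S. Borghesi, *Divisibility of characteristic numbers*, Geom. Topol. Monogr. 10 (2007), 63–74; arXiv:0903.4346.
* [Co] *Comparison of Lazard ring and diagonal of algebraic cobordism*, arXiv:2612.15456.
* [Ha1] O. Haution, *Involutions of varieties and Rost's degree formula*, arXiv:1403.3604.
* [Ha2] O. Haution, *Degree formula for the Euler characteristic*, arXiv:1103.4076.
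* [Hi] H. Hironaka, *Smoothing of algebraic cycles of small dimensions*, Amer. J. Math. 90 (1968).
* [Ho] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).
* [Kh] A. Khan, *Virtual fundamental classes of derived stacks I*, arXiv:1909.01332.
* [KR] A. Khan, D. Rydh, *Virtual Cartier divisors and blow-ups*, arXiv:1802.05702.
* [LM] M. Levine, F. Morel, *Algebraic Cobordism*, Springer, 2007.
* [LS] P. Lowrey, T. Schürg, *Derived algebraic cobordism*, arXiv:1211.7023.
* [Me] A. Merkurjev, *Steenrod operations and degree formulas*, J. reine angew. Math. 565 (2003).
* [Pr] E. Primozic, *Motivic Steenrod operations in characteristic $p$*, arXiv:1903.11185.
* [Qu] D. Quillen, *Elementary proofs of some results of cobordism theory using Steenrod operations*, Adv. Math. 7 (1971).
* [Ro] M. Rost, *On Frobenius, K-theory, and characteristic numbers*, notes, 2006, revised 2008.
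* [TO] J. Tate, F. Oort, *Group schemes of prime order*, Ann. Sci. École Norm. Sup. (4) 3 (1970).
* [Za] K. Zainoulline, *Degree formula for connective K-theory*, arXiv:0808.2592.
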